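\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Bin}{\mathrm{Bin}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\allowdisplaybreaks

\title{Tight Bounds for Bucketized Cuckoo Hashing with Deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A cuckoo hash table keeps each key in one of $d$ independent random bins of capacity $\ell$. For two decades, the target update time at load factor $1-\epsilon$ has been $O(\epsilon^{-1})$, but the known lower bounds are at most logarithmic in $\epsilon^{-1}$.

We prove that, once deletions are allowed, \emph{every} algorithm for maintaining a sufficiently large table needs $\Omega(1/(\epsilon\ell))$ amortized expected time per update. This holds for all $d$ and $\ell$, even if a table with $n$ keys may rehash, keep a small stash, and use $O(\epsilon n)$ extra words of memory. The main ingredient is a tight time--space tradeoff for inverting a function on a large batch of targets.

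For two hash functions and large bins, we determine the complexity up to a constant factor. At a small distance $\gamma$ below the load threshold, the optimal amortized update time is $\Theta(1/(\gamma\ell))$ as the table size grows. The algorithm attaining this bound handles any oblivious sequence of insertions, deletions, and reinsertions.
\end{abstract}

\section{Introduction}

A \emph{cuckoo hash table} \cite{PR04} consists of $m$ bins with $\ell$ slots each. It uses independent random hash functions $h_1,\dots,h_d$, and it must keep each key $x$ in one of the bins $h_1(x),\dots,h_d(x)$. The case $d=2$ is \emph{bucketized} cuckoo hashing \cite{DW07}, and the case $\ell=1$ is \emph{$d$-ary} cuckoo hashing \cite{FPSS05}. Either can hold $n=(1-\epsilon)\ell m$ keys while answering queries in worst-case time $O(\log\epsilon^{-1})$.

The papers that introduced these schemes conjectured that updates should take $O(\epsilon^{-1})$ time. For insertions, algorithms that meet this target were found only recently, by Kuszmaul and Mitzenmacher \cite{KM25} in the $d$-ary case and by Bell and Kuszmaul \cite{BK26} in the bucketized case. The latter algorithm works very close to the load threshold. At distance $\gamma$ from the threshold, it inserts a key in $O(\gamma^{-1})$ expected time.

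Is $\epsilon^{-1}$ the right target? The usual reason to think so is that deletions leave holes in random places, and that a hash value has only a small chance of pointing to a hole. This reasoning led Bender, Kuszmaul, and Zhou \cite{BKZ24} to conjecture that, in any open-addressed table, the product of worst-case query time and update time is $\Omega(\epsilon^{-1})$. But Krapivin and Kuszmaul \cite{KK26} refuted the conjecture. With a pair of strongly correlated hash functions, they achieve $O(\log\epsilon^{-1})$ time for all operations. They also prove a lower bound of $\Omega(\log\epsilon^{-1}/\log\log\epsilon^{-1})$ for tables with this query time. For cuckoo hashing itself, with its independent hash functions, this leaves an exponential gap.

This paper closes the gap. Fix $d$, $\ell$, and $\epsilon$, and let $m$ grow. We show that every cuckoo hash table supporting insertions and deletions needs
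\[
\Omega\bigl(1/(\epsilon\ell)\bigr)
\]
amortized expected time per update, even with $O(\epsilon n)$ extra words of $O(\log n)$ bits (Theorem~\ref{thm:lower}). Thus the conjecture of \cite{BKZ24} does hold for independent hash functions, and some departure from independence, as in \cite{KK26}, is necessary. For $d$-ary tables, the bound is within a logarithmic factor of the $O(\epsilon^{-1}\log\epsilon^{-1})$ amortized time that \cite{KM25} obtain with deletions.

For bucketized tables we get the exact order. Near the threshold the lower bound improves to $\Omega(1/(\gamma\ell))$, and we give an algorithm with amortized expected time $O(1/(\gamma\ell))$ (Theorem~\ref{thm:upper}). The same algorithm builds a table from scratch in $O(1)$ expected time per key, so the cost is due to deletions.

\paragraph{What makes a lower bound hard?}
Suppose that a key is deleted from bin $b$. To use the empty slot again, the table must find another key that hashes to $b$. In other words, it must invert a hash function at $b$. If every hash value that it looked up were freshly random, this would plainly be slow. There are two obstacles to making that argument.

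The first is \emph{advice}. A long-running table has seen all of its hash values many times. Even with no extra memory, it can record $\Theta(n)$ or more bits about them in its choices of which bin holds each key and how each bin is ordered. Advice of this kind can speed up inversion a great deal \cite{Hel80}.

The second is \emph{batching}. No particular hole has to be refilled. The table is forced to act only after $k=\Theta(\epsilon n)$ deletions, and then it can search for all $k$ holes at once.

Each obstacle alone is manageable. In particular, Yao's argument \cite{Yao90,DTT10} handles advice by showing that each successful inversion lets an encoder save about $\log m$ bits. In a batch, however, a successful query tells us only that its answer is one of $k$ targets. This saves about $\log(m/k)$ bits, which is a constant. The resulting bound is already vacuous for the amount of advice hidden in the layout of the table.

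\paragraph{Part 1: Inverting Many Targets at Once.}
In Section~\ref{sec:inversion}, we recover the missing factor of $\log m$. With $S$ bits of advice, inverting a constant fraction of $k$ random targets takes
\[
\Omega\left(\min\left\{m,\ k\cdot\frac{m\log m}{S}\right\}\right)
\]
adaptive queries (Theorem~\ref{thm:inversion}).

The proof introduces an observer who knows the function outside a small hidden set, and who sees only a faint trace of the algorithm's past queries. A potential argument shows that this observer can rarely guess which target will be found next. So, if the next query is likely to succeed, then learning its location must change the observer's opinion about that target. A location takes $O(\log m)$ bits to describe, and we arrange that it can change her opinion about only a short list of targets. The answer to the query lies in this list, which saves $\Omega(\log m)$ bits after all.

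\paragraph{Part 2: The Lower Bound.}
In Section~\ref{sec:lower}, we turn a cuckoo hash table into a batch inverter. For a table with $R$ bits of extra memory, the amortized update time is
\[
\Omega\left(\min\left\{\frac1{\gamma\ell},\ \frac{\log m}{\ell\log(d\ell)+R/m}\right\}\right).
\]
Here $\gamma\le\epsilon$ is the fraction of slots that are empty, not counting those left empty because too few keys hash to their bin. The second term comes from inversion with advice. Because of it, our bounds match only when $m$ is large, roughly $\log m\ge\gamma^{-1}\log\ell$. We do not determine the complexity for smaller tables.

\paragraph{Part 3: A Matching Algorithm.}
Rebuilding in linear time after every $\gamma n$ deletions would cost $\gamma^{-1}$ per update. In Section~\ref{sec:upper}, we reuse the holes between rebuilds, and so rebuild $\ell$ times less often. We take two ideas from Bell and Kuszmaul \cite{BK26}. The first is to prefer evicting keys whose second hash has never been used. The second is to test such a hash against the non-full bins while leaving the rest of its randomness intact. In place of their corruption graph, we use an amortization in the style of Brodal and Fagerberg \cite{BF99}, which tolerates deletions and reinsertions. Our time bound is amortized, whereas theirs applies to each insertion.

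\paragraph{Related work.}
The load threshold for bucketized cuckoo hashing was determined in \cite{CSW07,FR07}. Random-walk insertion has been analyzed for large bins by Frieze and Petti \cite{FP18}, and for $d$-ary tables up to the threshold by Bell and Frieze \cite{BF24}. For general open addressing, with arbitrary probe sequences and expected-time queries, the optimal time per operation is $\Theta(\log\log\epsilon^{-1})$ \cite{BKZ24}.

Lower bounds for inversion with advice have been proved by encoding \cite{Yao90,DTT10}, by presampling \cite{CDGS18}, and by multi-instance games in which the challenges arrive one at a time \cite{CGLQ20}. Our use of a random hidden set is related to the encoding in \cite{DTT10}. There a run avoids the hidden set with constant probability, whereas here it does so with exponentially small probability. We also use the pinning technique of \cite{Mon08,RT12}.

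\section{Preliminaries}

\subsection{Definitions and Notation}

We assume that $d\ge2$, that the hash functions are fully random and take constant time to evaluate, and that the universe of keys is sufficiently large. An \underline{update} inserts an absent key or deletes a present one. The table starts empty and never holds more than $n=(1-\epsilon)\ell m$ keys. Update sequences are \underline{oblivious}, meaning that they are fixed in advance. We write $z_+=\max(z,0)$.

The lower bound holds in the following generous model. The parameter $\gamma$ is defined in the next subsection.

\begin{definition}\label{def:model}
A \underline{cuckoo table with $R$ extra bits} keeps each key $x$ in one of the bins $h_1(x),\dots,h_d(x)$, or in a stash of at most $\gamma\ell m$ keys. It obeys these rules.
\begin{enumerate}
\item Evaluating one value $h_i(x)$ has \underline{cost} $1$. A \underline{rehash}, which replaces all the hash functions by fresh ones, has cost $m$. Everything else is free.
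\item An update that moves $x$ into bin $b$ must evaluate a hash of $x$ that equals $b$.
\item Whenever $n$ keys are present between two updates, the state consists of the positions of these keys, the set of stashed keys, and $R$ further bits. At other times, memory is unlimited.
\end{enumerate}
The table has free access to a random string, to the past updates, and to the number of past rehashes.
\end{definition}

Rule 2 only asks the table to know which hash it is using. It can then evaluate that hash again in constant time. So a lower bound on cost is also a lower bound on running time.

\subsection{The Gap $\gamma$}

Following \cite{BK26}, we count the slots that must stay empty for lack of keys. The \underline{leftover} of a list of bins is $\sum_{b\in[m]}(\ell-\text{number of occurrences of }b)_+$. Let $\Lambda(t)$ be the leftover of $t$ independent uniform bins.

\begin{definition}
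Let $\tilde\epsilon=\E[\Lambda(d\ell m)]/(\ell m)$. The \underline{gap} is $\gamma=\epsilon-\tilde\epsilon$. We always assume $\gamma>0$.
\end{definition}

Suppose that $d=2$, that $\ell$ is large, and that $\ell\le1.5\ln m$. Stirling's formula then gives
\begin{equation}\label{eq:tilde}
\tilde\epsilon=\Theta\bigl((2/e)^\ell\,\ell^{-3/2}\bigr).
\end{equation}
Bell and Kuszmaul \cite[Section 2.2]{BK26} carry out this calculation. They also show that the load threshold is $1-(1\pm e^{-\Omega(\ell)})\tilde\epsilon$, which is why we describe $\gamma$ as the distance from the threshold. Our proofs use only \eqref{eq:tilde} and the next lemma, which is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:leftover}
For all $d\ge2$ and $\ell\ge1$, the following hold.
\begin{enumerate}
\item[(a)] If $t\le t'$, then $\bigl(1-\frac{t'-t}{m}\bigr)\E[\Lambda(t)]\le\E[\Lambda(t')]\le\E[\Lambda(t)]$.
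\item[(b)] $\P(|\Lambda(t)-\E[\Lambda(t)]|\ge s)\le2e^{-2s^2/t}$.
\item[(c)] $d\ell\tilde\epsilon\le6\sqrt{\ell\tilde\epsilon}$.
\end{enumerate}
\end{lemma}

\subsection{Relative Entropy}

We write $D(\mu\|\nu)$ for relative entropy and $I$ for mutual information, both with natural logarithms. We use Pinsker's inequality, the joint convexity of $D$, and the variational inequality
\begin{equation}\label{eq:DV}
\E_\mu[g]\le D(\mu\|\nu)+\ln\E_\nu[e^g].
\end{equation}
If $\mu$ is $\nu$ conditioned on an event $E$, then $D(\mu\|\nu)=\ln(1/\nu(E))$.

The \underline{deficiency} of a random function $f:[N]\to[m]$ is its relative entropy from the uniform distribution. The chain rule has the following consequence. Suppose that $f$ has deficiency at most $S$ and that a decision tree reads some of its values. Conditioned on the values read, the rest of $f$ has deficiency at most $S$ on average. That deficiency, in turn, is at least the sum of the deficiencies of the individual unread values.

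\section{Inverting Many Targets at Once}\label{sec:inversion}

Let $f:[N]\to[m]$ be a random function. Independently of $f$, let $Y\subseteq[m]$ contain each element independently with probability $p$, and put $k=pm$. The elements of $Y$ are the \underline{targets}. An \underline{inverter} is given $Y$ and makes adaptive queries to $f$. A target is \underline{hit} if it is the answer to some query. Advice is modeled by letting the distribution of $f$ be non-uniform.

\begin{theorem}\label{thm:inversion}
There is a constant $c\in(0,1)$ such that the following holds for all sufficiently large $m$. Let $N\le m^2$, let $m^{-.1}\le p\le c$, and let $f$ have deficiency at most $S$. Suppose that an inverter makes at most $q$ queries, where
\[
q\le cm\qquad\text{and}\qquad Sq\le c\,km\ln m.
\]
Then it hits at most $k/10$ targets in expectation.
\end{theorem}

For $m\le S\le m\ln m$, both conditions are tight up to constants. A random permutation has deficiency at most $m$, and all targets can be found with $m$ queries. With $O(S)$ bits of advice, Hellman's method \cite{Hel80} inverts a permutation with $O(m\ln m/S)$ queries per target.

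\subsection{Definitions and Basic Properties}

Set $\delta=1/100$ and $r=e^{-2/\delta}/2$, and let $c$ be small in terms of these constants. In this section and the next, $o(\cdot)$ refers to $m\to\infty$.

We may assume that $q\ge\delta k$, since otherwise the theorem is trivial. By fixing coins, appending uniform values to $f$, and adding queries, we may assume that the inverter is deterministic and makes exactly $q$ distinct queries, whatever answers it receives. At \underline{step} $t\in\{0,\dots,q-1\}$, it queries $x_t$ and receives $y_t=f(x_t)$. Let $Q_t=\{x_0,\dots,x_{t-1}\}$.

The analysis uses four more random objects. They are generated independently of $f$, and the inverter does not see them.
\begin{enumerate}
\item The \underline{hidden set} $H\subseteq[N]$ contains each point independently with probability $\eta=\delta k/(2q)\le1/2$.
\item Each non-target is independently a \underline{decoy} with probability $\frac{p(1-r)}{r(1-p)}\le p/r$. Let $C$ be the set of targets and decoys. Given $C$, its elements are targets independently with probability $r$. The \underline{marked set} $A\subseteq C$ contains each target with probability $1/2$ and each decoy with probability $1-r$, independently.
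\item Let $J=\lceil\sqrt m\rceil$. Choose $v_1,\dots,v_J\in[m]$ and $j\in\{0,\dots,J-1\}$ uniformly and independently. The elements $v_1,\dots,v_j$ are \underline{pinned}. The variable $\Pi$ records this list and which of its entries are targets.
\item The time $\tau$ is uniform in $\{0,\dots,q-1\}$.
\end{enumerate}
Let $F$ be the expected number of decoys in $f(Q_q)$. The decoys do not affect the run, so $F\le pq/r\le ck/r$. Hence
\begin{equation}\label{eq:budgets}
F\ln(2/r)\le\delta k\qquad\text{and}\qquad q\ln\frac1{1-\eta}\le2\eta q=\delta k.
\end{equation}

\begin{definition}
The \underline{view} at time $t$ is $V_t=(H_t,A_t)$, where $H_t=H\setminus Q_t$ and $A_t=A\setminus f(Q_t)$. Define
\[
\kappa_y(V)=\P(y\in Y\mid f,C,\Pi,\,V_\tau=V),\qquad
\kappa_y(V,x)=\P(y\in Y\mid f,C,\Pi,\,V_\tau=V,\,x_\tau=x).
\]
\end{definition}

These are the observer's opinions before and after she learns the next query. To compute them, fix $f,C,\Pi$. Call a pair $(Y',t)$ a \underline{hypothesis}, and let $Q'$ be the set of the first $t$ queries on input $Y'$. The probability that $(Y,\tau)=(Y',t)$ and $V_\tau=(H',A')$ is
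\begin{equation}\label{eq:weight}
\frac{\P(Y=Y'\mid C,\Pi)}{q}\;
\one[Q'\cap H'=\emptyset]\;\one[f(Q')\cap A'=\emptyset]\;
\eta^{|H'|}(1-\eta)^{N-t-|H'|}\prod_{y\in C\setminus f(Q')}w_y.
\end{equation}
Here $w_y=1/2$ for $y\in Y'$, $w_y=1-r$ for $y\in A'\setminus Y'$, and $w_y=r$ otherwise. We call \eqref{eq:weight} the \underline{weight} of the hypothesis. Although we conditioned on all of $f$, the weights use only part of it.

\begin{lemma}\label{lem:local}
Let $V=(H',A')$. The numbers $\kappa_y(V)$ and $\kappa_y(V,x)$ depend on $f$ only through its values outside $H'$. If $f(x)\in A'$, then they do not change when $x$ is added to $H'$.
\end{lemma}
\begin{proof}
Run the inverter on $Y'$ using the values outside $H'$. If one of its first $t$ queries is in $H'$, the weight is zero. Otherwise we learn $Q'$, $f(Q')$, and the next query. This proves the first statement.

If $f(x)\in A'$, then every hypothesis of positive weight has $x\notin Q'$. So adding a new point $x$ to $H'$ multiplies all the weights by the same factor $\eta/(1-\eta)$.
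\end{proof}

Call step $t$ \underline{marked} if $y_t\in A_t$. A marked step is \underline{true} if $y_t\in Y$, and \underline{false} otherwise. Each hit target is marked with probability $1/2$, and it then gives exactly one true step. So it suffices to bound the number of true steps. We call a true step
\begin{itemize}
\item \underline{lucky} if $\kappa_{y_t}(V_t,x_t)\le2/3$;
\item \underline{predicted} if $\kappa_{y_t}(V_t)\ge1/2$;
\item \underline{informative} if it is neither lucky nor predicted.
\end{itemize}

\begin{lemma}\label{lem:lucky}
The expected number of lucky steps is at most $\delta k$.
\end{lemma}
\begin{proof}
Condition on $f,C,\Pi,V_\tau,x_\tau$. This determines $y_\tau$ and whether step $\tau$ is marked. If it is marked, then it is true with probability $\kappa_{y_\tau}(V_\tau,x_\tau)$. Thus step $\tau$ is at most twice as likely to be lucky as to be false. The expected number of false steps is at most $F$, and $2F\le\delta k$ by \eqref{eq:budgets}.
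\end{proof}

\subsection{Few Steps Are Predicted}

A single view says little about $Y$. However, the view changes over time, and the little that it says might always concern the next target. We rule this out with a potential that rises sharply at each predicted step, and that has little room to rise overall.

\begin{lemma}\label{lem:predicted}
The expected number of predicted steps is at most $\delta k+J$.
\end{lemma}
\begin{proof}
Fix $f,C,\Pi$. Let $\mu$ be the distribution of $V_\tau$, so that $\mu(V)$ is the total weight of all hypotheses at $V$. Let $\nu$ be the distribution of $V_0=(H,A)$, which is a product distribution. Define
\[
\Phi(V)=\ln\frac{\mu(V)}{\nu(V)}.
\]
We pass from $V_t$ to $V_{t+1}$ by first removing $y_t$ from $A_t$, if it is there, and then removing $x_t$ from $H_t$, if it is there. A removal may give positive weight to new hypotheses. This only increases $\mu$, so we ignore it.

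Removing a hidden point multiplies every positive weight by $(1-\eta)/\eta$. It multiplies $\nu$ by the same factor, so $\Phi$ does not decrease.

Now consider removing a mark $y$ from a view $V$. A positive weight is unchanged if $y\in Y'$, and is multiplied by $r/(1-r)$ otherwise. If $y$ is pinned, then all hypotheses agree on this factor and $\nu$ changes by the same factor, so again $\Phi$ does not decrease. Suppose that $y$ is not pinned, and write $\kappa=\kappa_y(V)$. Then $\mu$ is multiplied by at least
\[
\kappa+(1-\kappa)r\ge\max(\kappa,r).
\]
Under $\nu$, the element $y$ is unmarked with probability $r/2+(1-r)r\le3r/2$, so $\nu$ is multiplied by at most $2r$. Thus $\Phi$ changes by at least $-\ln2$ in every case, and by at least $\ln\frac1{2r}-\ln2$ if $\kappa\ge1/2$.

Next we bound the two endpoints. Since $\tau=0$ with probability $1/q$, we have $\Phi(V_0)\ge-\ln q$. If $\lambda$ is the distribution of $V_q$, then
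\[
\E[\Phi(V_q)]=D(\lambda\|\nu)-D(\lambda\|\mu)\le D(\lambda\|\nu).
\]
By convexity, we may bound the last divergence by conditioning both sides on $Y$ and averaging. Given $Y$, the view $V_q$ is distributed as $V_0$ conditioned on $H\cap Q_q=\emptyset$ and $A\cap f(Q_q)=\emptyset$. The conditional divergence is therefore
\[
q\ln\frac1{1-\eta}+|Y\cap f(Q_q)|\ln2+|(C\setminus Y)\cap f(Q_q)|\ln\frac1r.
\]

Finally, average over $f,C,\Pi$. Let $M$ be the expected number of predicted steps for which $y_t$ is not pinned. The expected number of marked steps is at most $k+F$. Summing the changes in $\Phi$ gives
\[
M\ln\frac1{2r}-(k+F)\ln2\le\ln q+\delta k+k\ln2+F\ln\frac1r.
\]
By \eqref{eq:budgets}, this implies $M\ln\frac1{2r}\le2k$, that is, $M\le\delta k$. At most $J$ marked steps have a pinned $y_t$.
\end{proof}

\subsection{Informative Steps Give Short Lists}

Define the lists
\[
L(V,x)=\{y\in[m]:\kappa_y(V,x)-\kappa_y(V)\ge1/6\},\qquad
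L_t=L\bigl((H_t\cup\{x_t\},A_t),\,x_t\bigr).
\]
By Lemma~\ref{lem:local}, every informative step has $y_t\in L_t$. The same lemma shows that $L_t$ can be computed without reading $f$ on $H_t\cup\{x_t\}$. The pins ensure that these lists are short.

\begin{lemma}\label{lem:lists}
We have $\E[|L_\tau|]=O(m^{.6}\ln m)$.
\end{lemma}
\begin{proof}
Write $G=(f,C,V_\tau)$, and let $\Pi_i$ be the value that $\Pi$ takes when $j=i$. The element $v_{i+1}$ is uniform and independent of $(G,\Pi_i,x_\tau,Y)$. So the chain rule gives
\[
\ln N\ge I(x_\tau;\Pi_J\mid G)
=\sum_{i=0}^{J-1}\frac1m\sum_{y\in[m]}I\bigl(x_\tau;\one[y\in Y]\mid G,\Pi_i\bigr)
=\frac Jm\sum_{y\in[m]}I\bigl(x_\tau;\one[y\in Y]\mid G,\Pi\bigr).
\]
By Pinsker's inequality, the term for $y$ in the last sum is at least
\[
2\,\E\bigl[(\kappa_y(V_\tau,x_\tau)-\kappa_y(V_\tau))^2\bigr]\ge\tfrac1{18}\,\P(y\in L(V_\tau,x_\tau)).
\]
Hence $\E[|L(V_\tau,x_\tau)|]\le18m\ln N/J$.

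The event $x_\tau\in H$ has probability $\eta$ and is independent of $L_\tau$. When it occurs, $L_\tau=L(V_\tau,x_\tau)$. Therefore $\E[|L_\tau|]\le18m\ln N/(J\eta)$. The lemma follows because $\eta\ge\delta m^{-.1}/2$.
\end{proof}

The lists are computed at many different times. We now express their effect in terms of the final hidden set alone.

\begin{definition}
Let $f'$ be an independent copy of $f$. For $x\in[N]$ and $y\in[m]$, define
\[
P_x(y)=\P_{f'}\bigl(f'(x)=y\ \big|\ f'\text{ agrees with }f\text{ outside }H_q\cup\{x\}\bigr),
\]
where $f$ and $H_q$ are held fixed. The point $x$ is \underline{exposed} if $P_x(f(x))\ge m^{-.9}$.
\end{definition}

\begin{lemma}\label{lem:unexposed}
The expected number of informative steps $t$ for which $x_t$ is not exposed is $o(k)$.
\end{lemma}
\begin{proof}
Fix $t$, an element $y\in[m]$, and all the randomness other than $f$. Consider the following decision tree. It runs the inverter for $t$ steps to find $x=x_t$. It then reads $f$ outside $H\cup\{x\}$, which is enough to determine $L_t$. Finally, it completes the run while pretending that $f(x)=y$. The tree never reads $f(x)$.

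Let $\pi$ be the conditional probability that $f(x)=y$, given the values that the tree has read. If $f(x)$ really is $y$, then the pretended run is the real one. In that case the tree has read exactly the values outside $H_q\cup\{x\}$, and $\pi=P_x(y)$. Hence
\[
\P(y\in L_t,\ y_t=y,\ x_t\text{ is not exposed})
=\E\bigl[\one[y\in L_t]\,\one[\pi<m^{-.9}]\,\pi\bigr]\le m^{-.9}\,\P(y\in L_t).
\]
Sum over $y$ and $t$, and average over the other randomness. By Lemma~\ref{lem:lists}, the total is at most $q\,m^{-.9}\,\E[|L_\tau|]=O(m^{.7}\ln m)$. This is $o(k)$, since $k\ge m^{.9}$.
\end{proof}

\subsection{Proving Theorem~\ref{thm:inversion}}

It remains to handle the exposed points. This is the only place where the deficiency of $f$ is used.

\begin{lemma}\label{lem:fewexposed}
The expected number of exposed points is at most $q+20S/(\eta\ln m)$.
\end{lemma}
\begin{proof}
A distribution $P$ on $[m]$ has deficiency $\sum_y\bigl(P(y)\ln(mP(y))-P(y)+1/m\bigr)$. Every term is nonnegative, and a term with $P(y)\ge m^{-.9}$ is at least $P(y)(.1\ln m-1)$. So the total mass of such $y$ is at most $20/\ln m$ times the deficiency.

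Fix $Y$ and $H$. The decision tree that runs the inverter and then reads $f$ outside $H$ leaves exactly the points of $H_q$ unread. Their conditional distributions are the $P_x$, whose deficiencies sum to at most $S$ on average. Thus the expected number of exposed points in $H_q$ is at most $20S/\ln m$.

Now fix $f$ and $Y$ instead, and let $x\notin Q_q$. Whether $x$ is exposed depends only on $H\setminus\{x\}$, and $x\in H_q$ independently with probability $\eta$. So the expected number of exposed points outside $Q_q$ is $1/\eta$ times the expected number in $H_q$. The set $Q_q$ contributes at most $q$ more.
\end{proof}

\begin{lemma}\label{lem:exposed}
The expected number of true steps $t$ for which $x_t$ is exposed is at most $2\delta k$.
\end{lemma}
\begin{proof}
Let $B$ be the image under $f$ of the exposed points. Distinct true steps have distinct answers, so it suffices to bound $|Y\cap B|$. Note that $B$ is a function of $f$ and $H_q$.

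Given $f$ and $Y$, the set $H_q$ is distributed as $H$ conditioned on avoiding $Q_q$. By \eqref{eq:budgets}, the relative entropy of $(f,Y,H_q)$ from $(f,Y,H)$ is at most $\delta k$. If $B$ were computed from $H$ in place of $H_q$, it would be independent of $Y$, and $g=|Y\cap B|-2p|B|$ would satisfy $\E[e^g]\le1$. So \eqref{eq:DV} and Lemma~\ref{lem:fewexposed} give
\[
\E[|Y\cap B|]\le\delta k+2p\,\E[|B|]
\le\delta k+2pq+\frac{80\,Sq}{\delta m\ln m}
\le\Bigl(\delta+2c+\frac{80c}{\delta}\Bigr)k\le2\delta k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inversion}]
Lemmas~\ref{lem:lucky}, \ref{lem:predicted}, \ref{lem:unexposed}, and \ref{lem:exposed} cover every true step. So the expected number of true steps is at most $4\delta k+o(k)$. The expected number of hit targets is twice this, which is less than $k/10$.
\end{proof}

\section{The Lower Bound for Cuckoo Hashing}\label{sec:lower}

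We now prove the following bound, in which $d$, $\ell$, $\epsilon$, and $R$ may all depend on $m$.

\begin{theorem}\label{thm:lower}
There is a constant $c_0>0$ such that the following holds for all sufficiently large $m$. Let $d\ge2$, $\ell\ge1$, and $\epsilon\ell\le c_0$, and put
\[
T=\min\left\{\frac1{\gamma\ell},\ \frac{\ln m}{\ell\ln(d\ell)+R/m}\right\}.
\]
For every cuckoo table with $R$ extra bits, there is an oblivious sequence of $t\ge n$ updates whose expected cost is at least $c_0Tt$.
\end{theorem}

Since $\gamma\le\epsilon$, this gives the bound $\Omega(1/(\epsilon\ell))$ from the introduction when $d,\ell,\epsilon$ are fixed and $R=O(\epsilon n\log n)$. (If $\epsilon\ell>c_0$, that time bound is trivial.)

\subsection{The Hard Sequence}

Let $c$ be the constant from Theorem~\ref{thm:inversion}. Inserting $n$ keys places at least $n-\gamma\ell m\ge n/2$ of them in bins, and so costs at least $n/2$. We may therefore assume that $T\ge100/c$. Set
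\[
\rho=\frac{100}{T\ell},\qquad p=1-(1-\rho)^\ell,\qquad k=pm,\qquad q=\lfloor cm\rfloor.
\]
Then $50/T\le p\le100/T\le c$. The definition of $T$ also gives
\begin{equation}\label{eq:params}
k\ge50\gamma\ell m,\qquad p\ge1/\ln m,\qquad d\ell\le m^{.1}.
\end{equation}

The sequence inserts $n$ keys and then performs $\lceil1/\rho\rceil$ \underline{rounds}. A round deletes each present key independently with probability $\rho$, and then inserts the same number of new keys. New keys are taken in order from a fixed list. The expected length of the sequence is at most $5n$. We may assume that its expected cost is at most $m^3$, since $m^3\ge5nT$.

Fix a round. Let $X$ be the set of keys present at its start, and let $X^+$ consist of the next $\lceil2\rho n\rceil\le6k$ new keys. Let $\sigma$ be the number of earlier rehashes. Call the round \underline{typical} if $\sigma\le m^3$ and all of its new keys lie in $X^+$. By Markov's inequality and a Chernoff bound, this has probability $1-o(1)$.

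Call a bin \underline{disturbed} if it is full at the start of the round and one of the keys then in it is deleted during the round. Call it \underline{refilled} if it is disturbed and is also full at the end.

\begin{lemma}\label{lem:refill}
With probability $1-o(1)$, either the table rehashes during the round, or at least $.8k$ bins are refilled.
\end{lemma}
\begin{proof}
Whenever $n$ keys are present, at most $(\epsilon+\gamma)\ell m\le2c_0m$ slots are empty. So at least $.99m$ bins start out full. Each is disturbed independently with probability $p$. With probability $1-o(1)$, at least $.9k$ bins are disturbed.

Consider the list of all hashes of the keys in $X\cup X^+$. It has at most $d\ell m+6dk=O(m^{1.1})$ entries. For a fresh choice of hash functions, parts (a) and (c) of Lemma~\ref{lem:leftover} show that its expected leftover is at least
\[
\tilde\epsilon\ell m-6d\ell\tilde\epsilon k\ge\tilde\epsilon\ell m-k/100.
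\]
By part (b), the leftover falls below $\tilde\epsilon\ell m-k/50$ with probability at most $e^{-\sqrt m}$. A union bound covers the first $m^3+1$ choices of hash functions. So we may assume that the round is typical, and that the leftover is at least $\tilde\epsilon\ell m-k/50$ for the functions in use.

A bin that occurs fewer than $\ell$ times in the list is not full at the start, so it is not disturbed. If there is no rehash, then at the end these bins have at least as many empty slots as the leftover. The number of empty slots in disturbed bins is therefore at most
\[
(\epsilon+\gamma)\ell m-\tilde\epsilon\ell m+k/50=2\gamma\ell m+k/50\le k/10,
\]
by \eqref{eq:params}. All but $k/10$ of the disturbed bins are refilled.
\end{proof}

\subsection{Proving Theorem~\ref{thm:lower}}

The table holds far more than $m$ bits of information about the hash functions, since the position of a key reveals one of its hashes. We separate those values from the others. For each key $x$ that starts the round in a bin, let $i(x)$ be the least index for which $h_{i(x)}(x)$ is that bin. Call these hash values \underline{used}. Let $f$ be the list of all the other current hash values of keys in $X\cup X^+$. It has at most $m^2$ entries.

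\begin{lemma}\label{lem:round}
The expected cost of the round is at least $q/10$.
\end{lemma}
\begin{proof}
We first bound the deficiency of $f$. Condition on the earlier updates, on the table's random string, and on all past and future hash values of keys outside $X\cup X^+$. Define the \underline{advice} to consist of $\sigma$, the $R$ extra bits, and the following information for each $x\in X$: either that $x$ is stashed, or the index $i(x)$ and the position of $x$ within its bin. If $\sigma>m^3$, replace the advice by a special symbol and take $f$ to be empty. The advice takes at most $e^{S_0}$ values, where
\[
S_0=R+n\ln(d\ell+1)+4\ln m\le3m\bigl(\ell\ln(d\ell)+R/m\bigr)\le\frac{3m\ln m}{T}\le\frac{k\ln m}{10}.
\]
A value $a$ of the advice specifies which hash functions are current. Conditioning on $a$ raises the probability of any outcome for these functions by a factor of at most $1/\P(a)$. Their conditional deficiency is thus at most $\ln(1/\P(a))$, whose average is at most $S_0$. Now condition on the used values as well. By the chain rule, the deficiency of $f$ is still at most $S_0$ on average. With probability at least $.9$, it is at most $k\ln m$.

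We have now conditioned on the entire state of the table at the start of the round. Let $Y$ consist of the disturbed bins, together with each initially non-full bin independently with probability $p$. Then $Y$ has the distribution required by Theorem~\ref{thm:inversion}. Moreover, $Y$ and the set of deleted keys are jointly independent of $f$.

An inverter that is given $Y$ can therefore sample the deleted keys from their conditional distribution and simulate the round. It queries $f$ whenever the table evaluates a hash value that we have not conditioned on. It gives up if the round is not typical, or if the cost would exceed $q$. Since $q<m$, it never has to simulate a rehash. Theorem~\ref{thm:inversion} applies whenever the deficiency is at most $k\ln m$. Otherwise, we bound the hits by $\E[|Y|]=k$. Overall, the expected number of hit targets is at most $k/10+k/10=.2k$.

On the other hand, suppose that the simulation finishes. A refilled bin $b$ ends up holding some key $x$ that did not start in $b$. By Rule 2, the table evaluated a hash of $x$ that equals $b$. This is not a used value, so $b$ is a hit target. If the expected cost of the round were below $q/10$, the simulation would finish with probability at least $.9-o(1)$. Lemma~\ref{lem:refill} would then give at least $.7k$ hit targets in expectation, a contradiction.
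\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemma~\ref{lem:round}, the expected total cost is at least $q/(10\rho)=T\ell q/1000=\Omega(Tn)$. The expected length is at most $5n$. So some fixed outcome of the random sequence has expected cost at least $c_0T$ times its length.
\end{proof}

\section{A Matching Algorithm: Reusing Holes between Rebuilds}\label{sec:upper}

In this section, $d=2$. We give an algorithm with the following guarantee.

\begin{theorem}\label{thm:upper}
Let $\ell$ be at least a sufficiently large constant, let $\ell\le1.5\ln m$, and let $.99^\ell\,\tilde\epsilon\le\gamma\le\ell^{-4}$. There is a bucketized cuckoo hash table, with no stash, that processes any oblivious sequence of $t$ updates in expected time $O(\ell m+t/(\gamma\ell))$. Besides its slots, it uses $O(m\log\ell)$ bits and $O(1)$ words.
\end{theorem}

If $\ln m\ge\gamma^{-1}\ln\ell$ and $R\le\gamma\ell m\ln m$, then the quantity $T$ in Theorem~\ref{thm:lower} is at least $1/(3\gamma\ell)$. So the two theorems match.

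\begin{corollary}
Let $\ell$ and $\gamma$ be as in Theorem~\ref{thm:upper}, and let $\ln m\ge\gamma^{-1}\ln\ell$. Among bucketized cuckoo tables with at most $\gamma\ell m\ln m$ extra bits, the optimal amortized expected update time is $\Theta(1/(\gamma\ell))$.
\end{corollary}

For the rest of the section, $o(\cdot)$ refers to $\ell\to\infty$, uniformly in $m$ and $\gamma$. Set
\[
\beta=.95^\ell,\qquad n_1=\ell m-\lfloor\beta m\rfloor,\qquad K=\lfloor\gamma\ell^2m/2000\rfloor.
\]
From \eqref{eq:tilde} and $m\ge e^{2\ell/3}$, we get
\begin{equation}\label{eq:sizes}
\gamma\ge e^{-.32\ell},\qquad\sqrt{\ell m}=o(\gamma\ell m),\qquad\ell\beta\tilde\epsilon=o(\gamma),\qquad K\le m/\ell^2.
\end{equation}

\subsection{Algorithm Definition}

Each key in the table is labeled \underline{fresh} or \underline{stale}. A fresh key always sits in its first bin. To \underline{place} a key $x$, start with $b=h_1(x)$ and repeat the first rule that applies.
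\begin{enumerate}
\item If $b$ is not full, put $x$ in $b$ and stop.
\item If $b$ contains a fresh key, evict one and put $x$ in its slot. This is a \underline{probe}.
\item Otherwise, evict a uniformly random key of $b$ and put $x$ in its slot. This is a \underline{fallback}.
\end{enumerate}
An evicted key is labeled stale. It becomes the new $x$, and its other bin becomes the new $b$. We say that the eviction \underline{lands} on that bin.

The algorithm runs in \underline{phases}, and it pads the table with numbered \underline{dummy} keys. Each phase has five stages.
\begin{description}
\item[Stage 1.] Rehash. Adjust the number of dummies so that there are $\max(n,n_1)$ keys in all. Shuffle these keys uniformly, declare them \underline{pending}, and regard the table as empty.
\item[Stage 2.] Place $n_1$ pending keys, labeling each one fresh. Let $L$ be the set of bins that are non-full afterwards, so that $|L|\le\beta m$.
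\item[Stage 3.] Sweep through the fresh keys $x$ in bins outside $L$. If $h_2(x)\in L$, label $x$ stale, and move it to $h_2(x)$ unless that bin is full.
\item[Stage 4.] If $n\ge n_1$, place the remaining pending keys, labeling them stale. Otherwise, delete $n_1-n$ dummies.
\item[Stage 5.] Serve $K$ updates. A deletion just removes its key. An insertion first deletes a dummy if $n$ keys are present, counting dummies. It then places the new key, labeling it stale.
\end{description}
We always delete the highest-numbered dummy. If a phase reaches $11\ell m$ evictions, we \underline{abandon} it and start a new one. The new phase includes all the real keys, among them any key in the middle of being moved. So every update eventually completes with all keys in valid positions, and a query only needs to examine two bins.

We analyze one phase as if it were never abandoned. The keys that it handles are determined before its hash functions are drawn, and there are at most $2\ell m$ of them. Let $\mathcal D$ be the set of keys that it deletes. If $n<n_1$, then $\epsilon>\beta/(2\ell)\ge2\tilde\epsilon$, and so $n_1-n\le2\gamma\ell m\le K$. Thus $|\mathcal D|\le2K$ in every case.

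For a bin $b$, let $D_b$ be the number of hashes of keys in $\mathcal D$ that equal $b$. For $b\notin L$, let $s_b$ be the number of keys in $b$ that the sweep labels stale. Given the outcome of Stage 2, $s_b$ is dominated by $\Bin(\ell,\beta)$. (If Stage 2 never ends, take $L=\emptyset$ and $s_b=0$.)

The sweep tells us only that the keys it leaves fresh have their second hashes outside $L$. Queries do not affect the state. So, given the history of the phase, a probe lands uniformly on either $[m]$ or $[m]\setminus L$. Reinsertions do not spoil this, because a reinserted key is always stale.

\subsection{Bounding the Number of Probes}

Most probes cannot reach the empty slots in $L$. We first show that nearly all of those slots are unavoidably empty, and that the other empty slots are well spread out.

\begin{lemma}\label{lem:holes}
With probability $1-o(1)$, both of the following hold throughout Stages 4 and 5.
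\begin{enumerate}
\item[(a)] The bins of $L$ contain at most $(\tilde\epsilon+o(\gamma))\ell m$ empty slots.
\item[(b)] Whenever the table holds at most $n$ keys, at least $\gamma\ell m/10$ bins outside $L$ are non-full.
\end{enumerate}
\end{lemma}
\begin{proof}
List the hash values in the order in which Stages 2 and 3 first examine them, and extend the list with independent uniform bins. Its entries are independent and uniform, so we write $\Lambda(t)$ for the leftover of its first $t$ entries.

In these two stages, a non-full bin receives a key whenever it appears in the list. It receives no other keys, because a fallback in Stage 2 sends a key to a bin from which it was evicted earlier. A bin of $L$ loses no keys. By the end of the sweep, we have examined both hashes of all $n_1$ keys, apart from the second hashes of fresh keys in $L$. That is at least $t_0=2\ell m-\lceil(\ell+2)\beta m\rceil$ values. So $L$ then has at most $\Lambda(t_0)$ empty slots. By Lemma~\ref{lem:leftover} and \eqref{eq:sizes}, with probability $1-o(1)$,
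\[
\Lambda(t_0)\le(1+O(\ell\beta))\,\tilde\epsilon\ell m+o(\gamma\ell m)=(\tilde\epsilon+o(\gamma))\ell m.
\]

At any later time, a bin $b$ has at most $D_b$ more empty slots than it had after the sweep. To see this, go back to the end of the sweep or to the last time that $b$ was full, whichever is later. There has been no eviction from $b$ since then, so every key that has left $b$ was deleted.

For (a), it remains to bound $\sum_{b\in L}D_b$. Among the hashes of the keys from Stage 1, at most $\ell|L|$ are examined in Stage 2 and lie in $L$. Each one not examined in Stage 2 lies in $L$ with probability at most $\beta$. The expected total is at most $3\beta\ell m$. The shuffle makes these keys symmetric, so each of them has at most $4\beta$ hashes in $L$ in expectation. For any other key, the bound is $2\beta$. Hence $\E[\sum_{b\in L}D_b]\le8\beta K=o(\gamma\ell m)$, and (a) follows from Markov's inequality.

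Now suppose that the table holds at most $n$ keys. By (a), at least $(1-o(1))\gamma\ell m$ slots outside $L$ are empty. A bin $b\notin L$ was full before the sweep, so it has at most
\[
s_b+D_b\le9+(s_b-8)_++(D_b-1)_+
\]
empty slots. Using $(s-8)_+\le\binom s9$ and $(D-1)_+\le\binom D2$, we get
\[
\E\Bigl[\sum_{b\notin L}\bigl((s_b-8)_++(D_b-1)_+\bigr)\Bigr]\le m(\ell\beta)^9+\frac{8K^2}{m}=o(\gamma\ell m),
\]
because $\beta^9\le e^{-.46\ell}$ and $e^{-.32\ell}\le\gamma\le\ell^{-4}$. So, with probability $1-o(1)$, at least $(1-o(1))\gamma\ell m/9$ bins outside $L$ are non-full at all such times.
\end{proof}

\begin{lemma}\label{lem:probes}
With probability at least $.9-o(1)$, the phase makes fewer than $.8\ell m$ probes.
\end{lemma}
\begin{proof}
\textbf{Stage 2.} We use the list from the previous proof. Once its first $t$ entries have been used, the table has exactly $\Lambda(t)$ empty slots. At least $\ell m-\Lambda(t)$ of these entries are first hashes. So the number of probes so far is at most $t-\ell m+\Lambda(t)$, which is nondecreasing in $t$.

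Let $t_1=\lceil1.4\ell m\rceil$. A Chernoff bound gives $\E[\Lambda(t_1)]\le\ell m\,e^{-(.4-\ln1.4)\ell}\le.94^\ell\ell m$. So $\Lambda(t_1)<\lfloor\beta m\rfloor$ with probability $1-o(1)$. In that case Stage 2 uses fewer than $t_1$ entries, and it makes at most $.41\ell m$ probes.

\textbf{Stage 4.} Let $Z_b$ count the landings on $b$ among the first $\lceil\ell m/3\rceil$ probes of this stage. If the stage makes fewer probes, make up the difference with independent uniform bins. Each landing is on a given $b\notin L$ with conditional probability at least $1/m$. Given the history up to the end of the sweep, we therefore have $\E[\ell^{-Z_b}]\le e^{-(\ell-1)/3}$. Also, given Stage 2, $\E[\ell^{s_b}]\le(1+\ell\beta)^\ell\le2$. Hence
\[
\E\Bigl[\sum_{b\notin L}(s_b-Z_b)_+\Bigr]\le\E\Bigl[\sum_{b\notin L}\ell^{\,s_b-Z_b}\Bigr]\le2m\,e^{-(\ell-1)/3}=o(\gamma\ell m).
\]
If the stage really makes this many probes, then the sum on the left bounds the number of empty slots outside $L$ afterwards. By Lemma~\ref{lem:holes}(a), except with probability $o(1)$, the table would then have fewer than $\epsilon\ell m$ empty slots in all. That is impossible, since it holds at most $n$ keys. So, with probability $1-o(1)$, Stage 4 makes at most $\ell m/3$ probes.

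\textbf{Stage 5.} Consider the probes made while at least $\gamma\ell m/10$ bins outside $L$ are non-full. Each ends its insertion with conditional probability at least $\gamma\ell/10$. Their expected number is therefore at most $10K/(\gamma\ell)\le\ell m/200$. With probability at least $.9$, there are at most $.05\ell m$ of them. By Lemma~\ref{lem:holes}(b), with probability $1-o(1)$ the stage makes no other probes.

The lemma follows because $.41+\frac13+.05<.8$.
\end{proof}

\subsection{Bounding the Number of Fallbacks}

Fallbacks reuse hash values, so we control them through the structure of the hash graph. Let $\Gamma$ be the multigraph on $[m]$ with an edge $\{h_1(x),h_2(x)\}$ for each key $x$ of the phase. Call $\Gamma$ \underline{sparse} if every nonempty set $U$ of at most $m/1000$ bins spans fewer than $\ell|U|/20$ edges. The probability that $\Gamma$ is not sparse is at most
\[
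\sum_{1\le u\le m/1000}\binom mu\binom{2\ell m}{\lceil\ell u/20\rceil}\Bigl(\frac um\Bigr)^{2\lceil\ell u/20\rceil}
\le\sum_{1\le u\le m/1000}\left(\frac{em}{u}\Bigl(\frac{40eu}{m}\Bigr)^{\ell/20}\right)^{u}=o(1).
\]
In this subsection, we stop the phase if it reaches $.8\ell m$ probes.

\begin{lemma}\label{lem:badbins}
With probability $1-o(1)$, fallbacks evict keys from at most $m/1000$ distinct bins.
\end{lemma}
\begin{proof}
Let $B_0$ consist of the following bins:
\begin{itemize}
\item the bins of $L$, and the bins with $s_b\ge1$;
\item both bins of each key inserted in Stage 4 or 5;
\item the bins on which at least $.85\ell$ probes land.
\end{itemize}
A probe lands on a given bin with conditional probability at most $1/((1-\beta)m)$. By a Chernoff bound, the last group has expected size $e^{-\Omega(\ell)}m$. Thus
\[
\E[|B_0|]\le\beta m+\ell\beta m+2(\beta m+K)+e^{-\Omega(\ell)}m=o(m).
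\]
We may assume that $|B_0|\le u$, where $u=\lfloor m/2000\rfloor$, and that $\Gamma$ is sparse.

Consider the first fallback at a bin $b\notin B_0$. The bin holds $\ell$ stale keys. Since $b\notin B_0$, each of them became stale through a probe. Fewer than $.85\ell$ of those probes landed on $b$. Each remaining key was sent from $b$ to a different bin, and can have returned only through a fallback there. So $b$ has more than $.15\ell$ edges to bins where a fallback has already occurred.

If $u$ bins outside $B_0$ had fallbacks, then the first $u$ of them, together with $B_0$, would form a set of at most $2u$ bins spanning more than $.15\ell u$ edges. This contradicts sparsity.
\end{proof}

\begin{lemma}\label{lem:fallbacks}
With probability $1-o(1)$, the phase makes fewer than $10\ell m$ fallbacks.
\end{lemma}
\begin{proof}
Fix hash functions for which $\Gamma$ is sparse, and a set $B$ of at most $m/1000$ bins. We assign each key to one of its two bins so that every bin of $B$ is assigned at most $\ell/10$ keys. A key that has a bin outside $B$ is assigned to such a bin. For the other keys, repeatedly remove a bin of minimum degree from the graph induced on $B$, and assign its remaining edges to it. Sparsity keeps that degree below $\ell/10$.

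Call a fallback \underline{wasted} if it takes place in a bin of $B$ and evicts a key assigned to that bin. Each fallback is wasted with conditional probability at most $1/10$. By the Azuma--Hoeffding inequality, more than a quarter of the first $10\ell m$ fallbacks are wasted with probability at most $e^{-.45\ell m}$. There are at most $2^m$ choices of $B$, so with probability $1-o(1)$ this happens for none of them. By Lemma~\ref{lem:badbins}, we may now take $B$ to be the set of bins where fallbacks occur.

Let $\Psi$ be the number of keys in the table that are not in their assigned bins. We count a key that is being moved as belonging to its destination. Initially $\Psi=0$. An insertion, a move in the sweep, or a probe raises $\Psi$ by at most one, and there are at most $3\ell m$ such events. Deletions do not raise $\Psi$. A wasted fallback raises $\Psi$ by at most one, and every other fallback lowers it by one. After $10\ell m$ fallbacks, we would have $\Psi\le3\ell m+2.5\ell m-7.5\ell m<0$, which is impossible.
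\end{proof}

\subsection{Run-Time Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Within each bin, keep the fresh, stale, and pending keys in consecutive blocks. Store the three block lengths and one bit for membership in $L$. This takes $O(m\log\ell)$ bits, and it lets us perform each eviction in constant time.

The rebuild is done in place. Pending keys wait in the slots that the algorithm regards as empty. When a placement needs such a slot, its occupant becomes the next pending key to be placed. If no key was displaced, a scan of the bins finds the next one. When the sweep needs such a slot, its occupant moves to the slot just vacated. These rules depend only on positions and on hash values already examined, so they respect the independence and symmetry used above.

A phase makes at most $11\ell m$ evictions. It spends $O(\ell m)$ time on shuffling and scanning, and $O(\ell)$ time on each of $O(K)$ lookups. So it takes $O(\ell m)$ time in all. By Lemmas~\ref{lem:probes} and \ref{lem:fallbacks}, a phase is abandoned with probability at most $1/2$, regardless of what happened in earlier phases. Otherwise it serves $K$ updates, or all the updates that remain. The expected number of phases is therefore $O(1+t/K)$, and the expected time is
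\[
O\bigl(\ell m\,(1+t/K)\bigr)=O\bigl(\ell m+t/(\gamma\ell)\bigr).\qedhere
\]
\end{proof}

\appendix
\section{Appendix}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:leftover}]
For (a), appending entries to a list cannot increase its leftover. A given bin is missed by all $t'-t$ new entries with probability at least $1-(t'-t)/m$, independently of the first $t$ entries. In that case its contribution is unchanged.

For (b), changing one entry changes the leftover by at most one, so McDiarmid's inequality applies.

For (c), we have $\ell\le d\ell/2$, so a Chernoff bound gives
\[
\ell\tilde\epsilon=\E\bigl[(\ell-\Bin(d\ell m,1/m))_+\bigr]\le\ell e^{-d\ell/8}.
\]
Therefore $d\sqrt{\ell\tilde\epsilon}\le d\ell\,e^{-d\ell/16}\le16/e<6$. Multiplying by $\sqrt{\ell\tilde\epsilon}$ completes the proof.
\end{proof}

\end{document}
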